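# q-TASEP converges to the KPZ fixed point and the directed landscape

Claude

*Autonomous unpublished manuscript*

**Abstract.** Ferrari and Vető proved that one particle of q-TASEP with step initial condition, observed at one time, has GUE Tracy–Widom fluctuations. We identify the full scaling limit. For every $q\in(0,1)$ and every density, q-TASEP with general initial data converges to the KPZ fixed point, and its basic coupling converges to the directed landscape. In particular, the Airy$_2$ limit predicted by Ferrari and Vető holds, and flat initial data have GOE Tracy–Widom fluctuations.

## 1. Introduction

### The model

Fix $q\in(0,1)$. In q-TASEP, particle $X_n$ jumps one step to the right at rate $1-q^{X_{n-1}-X_n-1}$. Put $Y_n=X_n+n$ and $\eta_n=Y_{n-1}-Y_n\ge0$. We allow $Y_n=+\infty$ for all $n$ below some index, meaning that those particles are absent.

All initial conditions are run in the *basic coupling*. Each $n\in\mathbb Z$ has a rate one Poisson clock, and each ring carries an independent mark $U\in\{0,1,\dots\}$ with $P(U\ge j)=q^j$. At a ring of clock $n$, $Y_n$ increases by one if and only if $U<\eta_n$.

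For $\mathbf u=(m,\sigma)$ and $\mathbf v=(n,\tau)$ with $m\le n$ and $\sigma\le\tau$, let $d(\mathbf u;\mathbf v)$ be the value of $Y_n(\tau)$ in the process started at time $\sigma$ from the step configuration: $Y_j=+\infty$ for $j<m$ and $Y_j=0$ for $j\ge m$. For other pairs put $d=+\infty$.

Fix $\alpha\in(0,1)$, which is $q^\theta$ in [FV] and corresponds to particle density $1/(1+\mu)$. With $p_j=\alpha q^j$, set
$$\mu=\sum_{j\ge0}\frac{p_j}{1-p_j},\qquad \kappa=\frac1\alpha\sum_{j\ge0}\frac{p_j}{(1-p_j)^2},\qquad \gamma^3=\sum_{j\ge0}\frac{p_j^2}{(1-p_j)^3}.$$
Let $\ell(n,\tau)=\alpha\tau-\mu n$, and define
$$\mathcal L_\epsilon(\mathbf u;\mathbf v)=-\epsilon\big(d(\mathbf u;\mathbf v)-\ell(\mathbf v)+\ell(\mathbf u)\big),\qquad \mathfrak h_\epsilon(\mathbf v)=-\epsilon\big(Y_n(\tau)-\ell(\mathbf v)\big),$$
$$[x,t]_\epsilon=\Big(\Big\lfloor \frac{t}{\gamma^3\epsilon^3}-\frac{2x}{\alpha\kappa\epsilon^2}\Big\rfloor,\ \frac{\kappa t}{\gamma^3\epsilon^3}\Big).$$
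We abbreviate $\mathcal L_\epsilon(x,s;y,t)=\mathcal L_\epsilon([x,s]_\epsilon;[y,t]_\epsilon)$ and $\mathfrak h_\epsilon(y,t)=\mathfrak h_\epsilon([y,t]_\epsilon)$.

Let $\mathcal L$ be the directed landscape and $S=\mathcal L(\cdot,0;\cdot,1)$ the Airy sheet [DOV]. Then $\mathcal A_2(y)=S(0,y)+y^2$ is the Airy$_2$ process. The KPZ fixed point [MQR] started from $f$ is, by [NQR],
$$\mathfrak h^f(y,t)=\sup_x\{f(x)+\mathcal L(x,0;y,t)\}.$$

### Previous results

Ferrari and Vető [FV] proved the one-point GUE limit for step data when $\alpha\le1/2$. Barraquand [Ba] removed this restriction and found the Baik–Ben Arous–Péché (BBP) transition caused by slow particles. Imamura and Sasamoto [IS] proved the one-point Baik–Rains limit for stationary data. Multi-point limits are conjectured in [FV], [IS] and [Ku]. To my knowledge, for fixed $q\in(0,1)$ no multi-point KPZ limit has been proved, nor a one-point limit for flat data.

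Convergence to the directed landscape is known for solvable last passage models [DOV, DV], the KPZ equation [Wu], the log-gamma polymer [Zh], and ASEP and the stochastic six-vertex model [ACH1, ACH2]. These results do not cover q-TASEP.

### New results

Call a family of deterministic initial conditions *admissible with limit $f$* if the following hold:

- $\mathfrak h_\epsilon(x,0)\le C(1+|x|)$ for a constant $C$.
- $f:\mathbb R\to[-\infty,\infty)$ is upper semicontinuous and not identically $-\infty$.
- $\limsup \mathfrak h_\epsilon(x_\epsilon,0)\le f(x)$ whenever $x_\epsilon\to x$, and for each $x$ some $x_\epsilon\to x$ has $\mathfrak h_\epsilon(x_\epsilon,0)\to f(x)$.

**Theorem 1.** Let $q,\alpha\in(0,1)$. As $\epsilon\to0$:

(a) For $s<t$, $\mathcal L_\epsilon(\cdot,s;\cdot,t)\Rightarrow\mathcal L(\cdot,s;\cdot,t)$ uniformly on compact subsets of $\mathbb R^2$.

(b) For admissible initial data with limit $f$ and $t>0$, $\mathfrak h_\epsilon(\cdot,t)\Rightarrow\mathfrak h^f(\cdot,t)$ uniformly on compact subsets of $\mathbb R$.

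Any finite number of these convergences hold jointly, with the same $\mathcal L$.

**Corollary 2.** (i) For step data and $\tau=\kappa N+cN^{2/3}/\alpha$, the process of [FV],
$$\xi_N(c)=\frac{\alpha\tau-(1+\mu)N-X_N(\tau)}{\gamma N^{1/3}}+\frac{c^2}{4\gamma^4},$$
converges in law to $\mathcal A_2(c/(2\gamma^2))$, uniformly on compact sets.

(ii) Let $X_n(0)=-\lfloor n/\rho\rfloor$ for $n\in\mathbb Z$, where $\rho\in(0,1)$. Choose $\alpha$ with $1+\mu=1/\rho$. Then $\mathfrak h_\epsilon(y,1)\Rightarrow2^{1/3}\mathcal A_1(2^{-2/3}y)$, where $\mathcal A_1$ is the Airy$_1$ process, and
$$\lim_{\tau\to\infty}P\Big(\frac{\alpha\tau-X_0(\tau)}{\gamma(\tau/\kappa)^{1/3}}\le r\Big)=F_{\rm GOE}(2^{2/3}r).$$

### Method and credits

Although q-TASEP is not a last passage model, Section 3 shows that it obeys variational formulas up to polylogarithmic errors. Aggarwal, Corwin and Hegde [ACH2] obtained such a formula for ASEP from an overtaking estimate, and label processes like ours appear in [BKS].

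These formulas turn slow particles into Brownian test functions. We then use Virág's idea [Vi] that BBP statistics determine the KPZ fixed point. Lemma 7 is a version of his construction, which rests on [DW], and we prove it in full. The characterization of Dauvergne and Zhang [DZ] then identifies the landscape. Tightness comes from stationarity and an exact symmetry.

## 2. Preliminaries

### Elementary facts

Regard $\eta_n$ as a number of *customers* at site $n$. A jump of particle $n$ moves a customer from $n$ to $n+1$. Thus $d((m,\sigma);(n,\tau))$ counts departures from site $n$ up to time $\tau$, when an infinite *pile* is put on site $m$ of an empty system at time $\sigma$.

The update rule preserves each of the orders $\eta\le\eta'$ and $Y\le Y'$, and commutes with adding an integer to $Y$. Comparison with a shifted step configuration gives
$$\mathfrak h_\epsilon(\mathbf v)\ge\mathfrak h_\epsilon(\mathbf u)+\mathcal L_\epsilon(\mathbf u;\mathbf v),\qquad \mathcal L_\epsilon(\mathbf u;\mathbf w)\ge\mathcal L_\epsilon(\mathbf u;\mathbf v)+\mathcal L_\epsilon(\mathbf v;\mathbf w).\tag{1}$$

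We also use a **sandwich principle**. If $Z\le Z'$ and both converge in law to the same real random variable, then $Z'-Z\to0$ in probability. Indeed, $E[\arctan Z'-\arctan Z]\to0$. This applies equally to iterated limits, understood as $\lim\limsup$.

### Quoted results

Besides the Fredholm formula recalled in Section 4, we use the following.

**(A) Stationarity and Burke's theorem** [BC, IS, Ke]. For $a\in(0,1)$, i.i.d. gaps with law $\mathsf g_a(j)=(a;q)_\infty a^j/(q;q)_j$ are stationary. In the stationary process, $Y_n(\cdot)-Y_n(0)$ is a Poisson process of rate $a$.

**(B) Brownian last passage percolation.** For $\nu\in\mathbb R^k$, let $B_i$ be independent Brownian motions of variance 2 and drift $\nu_i$. Set
$$W^\nu(t)=\max_{0=t_0\le\dots\le t_k=t}\sum_{i=1}^k\big(B_i(t_i)-B_i(t_{i-1})\big).$$
Let $\mathbf H$ be $k\times k$ Hermitian Brownian motion with entries of variance $2t$. Then $W^\nu(t)$ and $\lambda_{\max}(\mathbf H(t)+t\operatorname{diag}\nu)$ have the same law as processes [OC, FW].

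**(C) Warren's theorem** ([Wa, §§3–4]; see [AOW, §3] for general starting points). Let $\nu_1<\dots<\nu_k$. Choose a uniform Gelfand–Tsetlin pattern $(\lambda_i^j)_{1\le i\le j\le k}$, with $\lambda^j_i\le\lambda^{j-1}_i\le\lambda^j_{i+1}$ and top row $\lambda^k=\nu$. Independently, let $V_i(t)$ be the driftless passage value over $[0,t]$ through lines $i,\dots,k$. Then $\max_i(\lambda^i_i+V_i(t))$ and $\lambda_{\max}(\operatorname{diag}\nu+\mathbf H(t))$ have the same law as processes.

**(D) GUE.** Let $\mathbf G_n$ be a GUE matrix with entries of variance one. By [LR], for $0<r\le n^{2/3}$,
$$P\big(\lambda_{\max}(\mathbf G_n)>2\sqrt n+rn^{-1/6}\big)\le Ce^{-cr^{3/2}}.$$
Add to $\mathbf G_n$ a matrix of fixed rank with nonzero eigenvalues $\sqrt n+(b_i+o(1))n^{1/6}$. Then $n^{1/6}(\lambda_{\max}-2\sqrt n)$ has the continuous limiting distribution function $\mathrm{BBP}_{\mathbf b}(r)=\det(I-K_{\mathbf b})_{L^2(r,\infty)}$ [Pe, AFM, BV], where
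$$K_{\mathbf b}(\lambda,\lambda')=\frac1{(2\pi i)^2}\iint\frac{e^{z^3/3-\lambda z}}{e^{w^3/3-\lambda'w}}\prod_i\frac{z-b_i}{w-b_i}\,\frac{dz\,dw}{z-w}.$$
The contours are the usual upward Airy contours, with $w$ to the right of the $b_i$ and $z$ to the right of $w$. Rank zero gives $F_{\rm GUE}$.

**(E) The Airy sheet** [DOV]. Let $P_n(x,y)$ be the last passage value through $n$ standard Brownian lines from time $2xn^{-1/3}$ to time $1+2yn^{-1/3}$. Then, uniformly on compact sets,
$$S_n^{\rm Br}(x,y):=n^{1/6}\big(P_n(x,y)-2\sqrt n-2(y-x)n^{1/6}\big)\Rightarrow S(x,y).$$

**(F) Characterization of $\mathcal L$** [DZ, Theorem 1.3]. Let NW be the set of functions that take rational values on a nonempty finite subset of $\mathbb Q$ and equal $-\infty$ elsewhere. Suppose random operators $\mathcal K_{s,t}$ on NW, for rational $s\le t$, satisfy:

1. $\mathcal K_{s,t}f$ has the law of $\mathfrak h^f(\cdot,t-s)$, interpreted as $f$ when $s=t$.
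2. Operators for disjoint time intervals are independent.
3. For $s\le r<t$ and $f,g\in{\rm NW}$, $g\le\mathcal K_{s,r}f$ implies $\mathcal K_{r,t}g\le\mathcal K_{s,t}f$.
4. $\mathcal K_{s,t}(f+c)=\mathcal K_{s,t}f+c$ for rational $c$.

Then there is a directed landscape with $\mathcal K_{s,t}f(y)=\max_x\{f(x)+\mathcal L(x,s;y,t)\}$ for all rational $s<t$, all $f\in{\rm NW}$ and all $y$.

## 3. Approximate variational formulas

Fix $\mathbf v=(n,\tau)$ and entry points $\mathbf u_j=(m_j,\sigma_j)$, $1\le j\le M$, with
$$n\ge m_1\ge\dots\ge m_M,\qquad \sigma_1\le\dots\le\sigma_M\le\tau.$$
Into an empty system, insert a batch of $b_j<\infty$ customers at $\mathbf u_j$ for each $j<M$, and a pile at $\mathbf u_M$. The *output* $J$ is the number of departures from site $n$ by time $\tau$. Put
$$J^*=\min_{1\le j\le M}\{b_1+\dots+b_{j-1}+d(\mathbf u_j;\mathbf v)\}.$$

**Lemma 3.** We have $J\le J^*$. Conditionally on the ring times, for $K\ge1$,
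$$P\big(J<J^*-K\lceil\log_2M\rceil\big)\le CMe^{-cK^2},$$
where $C,c>0$ depend only on $q$.

*Proof.* For $i\le j$, let $J_{ij}$ be $b_1+\dots+b_{i-1}$ plus the output of the system with batches $i,\dots,j-1$ and a pile at $\mathbf u_j$. Thus $J=J_{1M}$ and $J^*=\min_jJ_{jj}$. For $i\le k<j$, let $\Delta=\min(J_{ik},J_{k+1,j})-J_{ij}$. We claim that
$$\Delta\ge0,\qquad P(\Delta\ge K)\le Ce^{-cK^2}.\tag{2}$$
Repeated bisection of $\{1,\dots,M\}$ uses $M-1$ splits and has depth $\lceil\log_2M\rceil$, so (2) proves the lemma.

Consider three systems $\eta^1\le\eta^2\le\eta^3$:

- $\eta^1$ has batches $k+1,\dots,j-1$ and a pile at $\mathbf u_j$;
- $\eta^2$ has, in addition, batches $i,\dots,k$;
- $\eta^3$ has, in addition, a pile at $\mathbf u_k$.

The third system has the same output as the one defining $J_{ik}$. Indeed, from time $\sigma_k$ on, site $m_k$ releases a customer at every ring, whatever enters at or behind it.

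Replace the piles by $L$ customers. There are finitely many relevant rings, so almost surely the outputs are unchanged for all large $L$. It suffices to prove a bound uniform in $L$.

Call the customers of $\eta^2-\eta^1$ red and those of $\eta^3-\eta^2$ blue. At time $\tau$,
$$J_{k+1,j}-J_{ij}=\#\{\text{red at sites}\le n\},\qquad J_{ik}-J_{ij}=\#\{\text{blue at sites}>n\}.\tag{3}$$
In particular $\Delta\ge0$.

Suppose a clock rings at a site with $e$ customers of $\eta^1$, $a$ red customers and $b$ blue customers. A red customer moves if $e\le U<e+a$, and a blue one moves if $e+a\le U<e+a+b$. Now condition on the whole trajectories of $\eta^1$ and $\eta^3$. This confines each mark to an interval and leaves the marks independent. The moves of $\eta^3-\eta^1$ become deterministic. Given the earlier colours, the customer that moves is red with probability
$$(1-q^a)/(1-q^{a+b}).\tag{4}$$

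Label the coloured customers in order of insertion, with the blue ones last, and always move the lowest label at a site. Since the $m_j$ are nonincreasing, position remains a nonincreasing function of label. In particular, the labels at any one site form an interval.

The colours form a word $\omega$. Let $\operatorname{inv}(\omega)$ count the pairs in which a blue letter precedes a red one. Initially $\operatorname{inv}=0$.

Just before each move, resample the order of the letters at the departure site, with probability proportional to $q^{\operatorname{inv}}$. This does not change the colour counts at any site. The first of these letters is then red with probability
$$\binom{a+b-1}{a-1}_q\Big/\binom{a+b}{a}_q,$$
which equals (4). So this procedure realizes the correct conditional law of the colour counts.

Each resampling acts on a deterministic block of labels, and so preserves the measure $q^{\operatorname{inv}(\omega)}$. The initial point mass is bounded by that measure. Hence the final word equals $\omega$ with probability at most $q^{\operatorname{inv}(\omega)}$.

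The number of words with $r$ inversions is at most the number of partitions of $r$, which is $e^{O(\sqrt r)}$. By (3), $\Delta\ge K$ forces at least $K^2$ inversions. Summing over $r\ge K^2$ gives (2). ∎

**Corollary 4.** Fix $T$, and allow the clock rates to be any numbers in $(0,1]$. With probability tending to one, the following holds simultaneously for all sites and times of absolute value at most $T\epsilon^{-3}$. For $m\le l<n$ and $\sigma\le\tau$,
$$d((m,\sigma);(n,\tau))=\min_{\sigma\le r\le\tau}\{d((m,\sigma);(l,r))+d((l+1,r);(n,\tau))\}+O(\log^2\epsilon).\tag{5}$$
Likewise, for any given initial condition independent of the clocks and marks, and $\tau\ge0$,
$$Y_n(\tau)=\inf_m\{Y_m(0)+d((m,0);(n,\tau))\}+O(\log^2\epsilon).\tag{6}$$

*Proof.* Both left sides are at most the respective minima, by (1) and $Y_{l+1}\le Y_l$.

For the lower bound in (5), condition also on the marks at sites $\le l$. Apply Lemma 3 with one customer entering site $l+1$ at each departure time $r_j$ from site $l$, and with a pile at $(l+1,\tau)$, which has no effect. Distinct clocks never ring together. Hence each term of $J^*$ is a value of the expression in braces, with $r$ slightly less than $r_j$ or with $r=\tau$.

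For (6), first replace $Y_m(0)$ by $+\infty$ for $m<-\epsilon^{-4}$. The resulting disagreement advances by at most one site per ring of the clock at its front. With probability tending to one, it does not reach the sites under consideration by time $T\epsilon^{-3}$. Now apply Lemma 3 with entry points $(n,0),(n-1,0),\dots$ and the initial gaps as batches, ending at the first infinite gap. Then $J=Y_n(\tau)-Y_n(0)$, and the partial sums of the batches are $Y_m(0)-Y_n(0)$.

With probability tending to one, there are at most $\epsilon^{-8}$ relevant rings. Given their times, there are only polynomially many distinct instances of (5) and (6), each with polynomial $M$. Take $K=|\log\epsilon|$ and use a union bound. ∎

## 4. One-point asymptotics with slow particles

In Sections 4 and 5, $\epsilon=1/(\gamma N^{1/3})$. We need the BBP limit with distinct parameters. In [Ba] this extension is only stated in a remark, so we prove it. The contours follow [FV, Ba].

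**Proposition 5.** Fix $k\ge0$ and $\nu_1,\dots,\nu_k<0$, and let $D_N\to D$. Start $N+k$ particles from step data. Let $N$ of their clocks have rate 1 and the others have rates $a_i=\alpha(1-\epsilon\nu_i/2)$, in any order. For $\tau=\kappa N+2D_N/(\alpha\epsilon^2)$,
$$P\big(-\epsilon(Y_{N+k}(\tau)-\alpha\tau+\mu N)\le r\big)\to\mathrm{BBP}_{\mathbf b}(r+D^2),\qquad b_i=D+\nu_i/2.$$

*Proof.* **The exact formula.** Put $M=\alpha\tau-\mu N-r/\epsilon$. Let $\Phi(u)$ be any constant multiple of
$$u^{-M}e^{\alpha\tau u}(\alpha u;q)_\infty^N\prod_{i=1}^k(\alpha u/a_i;q)_\infty.$$
All rates exceed $\alpha$. We use [BCF, Theorem 4.13] (see also [FV, Ba]) with $\zeta=-q^{-M}$ and $w=\alpha u$. It states that
$$E\Big[\frac1{(-q^{Y_{N+k}(\tau)-M};q)_\infty}\Big]=\det(I-\mathsf K)_{L^2(\mathcal C)}.\tag{7}$$
Here $\mathcal C=\{1+\varrho e^{\pm i\varphi}:\varrho\ge0\}$ is oriented upward and carries the measure $du/(2\pi i)$, and $0<\varphi<\pi/4$. After straightening the inner contour, the kernel is
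$$\mathsf K(u,u')=\frac1{2\pi i}\int_{R+i\mathbb R}\frac{\pi}{\sin(-\pi s)}\frac{\Phi(q^su)}{\Phi(u)}\frac{ds}{q^su-u'}+\sum_{1\le j<R}\frac{(-1)^j\Phi(q^ju)}{\Phi(u)(q^ju-u')}.\tag{8}$$
Any noninteger $R>0$ with $q^R|u|<1$ may be used, and $(q^su)^{-M}$ means $q^{-Ms}u^{-M}$.

For fixed $N$, the factor $e^{\alpha\tau u}$ makes $\mathsf K=O(e^{-c|u|})$ uniformly as $\varphi\uparrow\pi/4$. By dominated convergence we may take $\varphi=\pi/4$.

Define
$$\Theta(u)=\sum_{j\ge0}\Big(\frac{p_ju-p_j^2\log u}{(1-p_j)^2}+\log(1-p_ju)\Big).$$
With $c_j=p_j^2/(1-p_j)^2$,
$$\Theta'(u)=-\sum_j\frac{c_j(u-1)^2}{u(1-p_ju)},\qquad \Theta(u)-\Theta(1)=-\frac{\gamma^3}3(u-1)^3+O(|u-1|^4).$$
Normalize $\Phi$ as
$$\Phi(u)=\exp\Big\{N(\Theta(u)-\Theta(1))+\frac{2D_N}{\epsilon^2}(u-1-\log u)+\frac r\epsilon\log u\Big\}\prod_i\frac{(\alpha u/a_i;q)_\infty}{\epsilon\,(q;q)_\infty}.$$
Then, locally uniformly,
$$\Phi(e^{-\epsilon z})\to\Psi(z):=e^{z^3/3+Dz^2-rz}\prod_i(z-\nu_i/2).$$

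**Monotonicity of $\operatorname{Re}\Theta$.** Along $u=1+\varrho e^{i\pi/4}$, for $\varrho>0$,
$$\frac{d}{d\varrho}\operatorname{Re}\Theta=\sum_j\frac{c_j\varrho^2(1-p_j+p_j\varrho^2)}{\sqrt2\,|u(1-p_ju)|^2}>0.\tag{9}$$
Along a circle centred at 0,
$$\frac{d\operatorname{Re}\Theta}{d\operatorname{Re}u}=\sum_jp_j\Big(\frac1{(1-p_j)^2}-\frac1{|1-p_ju|^2}\Big),\tag{10}$$
which is nonnegative when $\operatorname{Re}u\le1$. For $u=1+a+ib$ with $0\le a\le b$ and $b>0$, the radial derivative is positive:
$$\operatorname{Re}(u\Theta'(u))=\sum_jc_j\frac{(1-p_j)(b^2-a^2)+p_ja(a^2+b^2)}{|1-p_ju|^2}>0.\tag{11}$$

It follows that $\operatorname{Re}\Theta(q^ju)<\operatorname{Re}\Theta(u)$ whenever $u\in\mathcal C$, $j\ge1$ and $|q^ju|\ge1$. To see this, start at $q^ju$. If its real part is less than 1, rotate toward the positive axis until the real part is 1. Then move radially outward to $\mathcal C$, and finally follow $\mathcal C$ to $u$. Apply (10), (11) and (9) to the three legs. The last two legs cannot both be trivial.

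For large $u\in\mathcal C$, the difference $\operatorname{Re}(\Theta(u)-\Theta(q^ju))$ is at least $\alpha\kappa(1-q)\operatorname{Re}u-O(\log^2|u|)$, uniformly over $j\ge1$ with $|q^ju|\ge1/2$. By compactness, for each $\delta>0$ there is therefore $c>0$ such that
$$\operatorname{Re}\Theta(u)-\Theta(1)\ge c|u|,\qquad \operatorname{Re}\big(\Theta(u)-\Theta(q^ju)\big)\ge c|u|\tag{12}$$
for $u\in\mathcal C$ with $|u-1|>\delta$, and $j\ge1$ with $|q^ju|\ge1-c$.

**Bounds on the kernel.** On the circle of radius $e^{-z_0\epsilon}$, (10) is at least $cz_0\epsilon$ for small $\epsilon$. Fix $z_0>|D|$ so large that $N$ times this bound dominates $2|D_N|\epsilon^{-2}$. Then
$$|\Phi(e^{-z_0\epsilon+i\phi})|\le Ce^{-c\phi^2/\epsilon^2},\qquad|\phi|\le\pi,\tag{13}$$
and the same holds with $2z_0$ in place of $z_0$.

Write $u=1-\epsilon w$ and $u'=1-\epsilon w'$, and fix a small $\delta$.

Suppose first that $|u-1|\le\delta$. Taylor expansion and $\nu_i<0$ give $|\Phi(u)|^{-1}\le Ce^{-c|w|^3}$. Choose $R$ with $q^R|u|=e^{-z_0\epsilon}$. Then $c\epsilon\le R<1/2$, so the sum in (8) is empty. Also
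$$|q^su-u'|\ge c\epsilon,\qquad |1/\sin\pi s|\le Ce^{-|\operatorname{Im}s|}/|s|.$$
The function $|\Phi(q^su)|$ is periodic in $\operatorname{Im}s$. By (13), the central period contributes $O(e^{-c|w|^3})$ to $\epsilon\mathsf K$. All other periods together contribute $O(\epsilon e^{-c|w|^3})$. Substituting $q^su=e^{-\epsilon z}$ in the central period gives
$$\epsilon\mathsf K(u,u')\to\mathsf K_\infty(w,w')=\frac1{2\pi i}\int_{z_0+i\mathbb R}\frac{\Psi(z)}{\Psi(w)}\frac{dz}{(z-w)(z-w')}.$$

Suppose next that $|u-1|>\delta$. Choose $q^R|u|\in\{e^{-z_0\epsilon},e^{-2z_0\epsilon}\}$ so that $R$ is at distance at least $c\epsilon$ from the integers. The sum in (8) has $O(1+\log|u|)$ terms, and $|q^ju-u'|\ge(1-q)/\sqrt2$. The factors not involving $\Theta$ contribute at most $e^{O(N^{2/3}|u|)}$. By (12) and (13), $|\mathsf K(u,u')|\le Ce^{-cN|u|}$.

**The limit.** In both cases $\epsilon|\mathsf K|\le Ce^{-c|w|}$, uniformly in $u'$. Hadamard's inequality and dominated convergence show that (7) tends to $\det(I-\mathsf K_\infty)$. The limiting contour runs upward from $e^{-3\pi i/4}\infty$ through 0 to $e^{3\pi i/4}\infty$, so it passes to the right of each $\nu_i/2$.

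Write $(z-w)^{-1}=\int_0^\infty e^{-\lambda(z-w)}d\lambda$, use $\det(I-AB)=\det(I-BA)$, and shift $z$ and $w$ by $D$. The determinant becomes $\mathrm{BBP}_{\mathbf b}(r+D^2)$.

Finally, $1/(-q^{y/\epsilon};q)_\infty\to\mathbf 1_{y>0}$ uniformly away from $y=0$. Since $\mathrm{BBP}_{\mathbf b}$ is continuous, the proposition follows. ∎

## 5. From slow particles to multi-point laws

Put $\sigma(x)=2x/(\alpha\epsilon^2)$ and
$$S_N(x,y)=\mathcal L_\epsilon\big((1,\sigma(x));(N,\kappa N+\sigma(y))\big).$$
Proposition 5 with $k=0$ gives $S_N(x,y)\Rightarrow S(x,y)$ at each single point.

Fix $x_0,y_0\in\mathbb R$. For functions $F,G$ on $[0,\infty)$ and a function $K$ on $\mathbb R^2$, write
$$\langle F,K,G\rangle=\sup_{s,t\ge0}\{F(s)+K(x_0+s,y_0-t)+G(t)\}.$$
The three arguments are always independent.

**Lemma 6.** If all entries of $\nu\in\mathbb R^k$ and $\nu'\in\mathbb R^l$ are negative, then
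$$\langle W^\nu,S_N,W^{\nu'}\rangle\Rightarrow\langle W^\nu,S,W^{\nu'}\rangle.$$
Also $\langle0,S,0\rangle<\infty$ almost surely.

*Proof.* Let $D=y_0-x_0$, and let $\mathbf b$ consist of the numbers $D+\nu_i/2$ and $D+\nu'_j/2$.

Put $k$ slow sites before the sites $1,\dots,N$, with rates $\alpha(1-\epsilon\nu_i/2)$. Put $l$ slow sites after them, with the rates corresponding to $\nu'$ in reverse order. Consider
$$Z_N=-\epsilon\Big(d\big((1-k,\sigma(x_0));(N+l,\kappa N+\sigma(y_0))\big)-\alpha(\kappa N+\sigma(D))+\mu N\Big).$$
By Proposition 5, $Z_N$ has limiting distribution function $\mathrm{BBP}_{\mathbf b}(\cdot+D^2)$.

Across a single site, $d$ is an increment of that site's Poisson process $\Pi$. Apply (5) $k+l$ times to split off the slow sites. This gives $Z_N=\langle F_N,S_N,G_N\rangle+o_P(1)$. Here $F_N$ and $G_N$ are last passage values across the lines $x\mapsto-\epsilon(\Pi(\sigma(x))-\alpha\sigma(x))$, read forward from the initial time for $F_N$ and backward from the final time for $G_N$. Only $s,t\le C/\epsilon$ matter, since $S_N=-\infty$ otherwise.

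Consider a line of rate $a=\alpha(1-\epsilon\nu_i/2)$. By the Komlós–Major–Tusnády coupling, uniformly on this range it equals
$$\nu_ix+\sqrt{a/\alpha}\,B(x)+O_P(\epsilon\log N)=\nu_ix+B(x)+O_P(\epsilon^{1/2}),$$
where $B$ is a Brownian motion of variance 2. Hence $Z_N=\langle W^\nu,S_N,W^{\nu'}\rangle+o_P(1)$.

It remains to show that $\langle W^\nu,S,W^{\nu'}\rangle$ has the same BBP law. For arbitrary real drifts, $\langle W^\nu,S_n^{\rm Br},W^{\nu'}\rangle$ is a rescaled passage value through $n+k+l$ standard Brownian lines over a time $T=1+2Dn^{-1/3}$. The extra lines have drifts $\sqrt n+\nu_in^{1/6}/2$ and $\sqrt n+\nu_j'n^{1/6}/2$. We have
$$\sqrt T\big(\sqrt n+\nu_in^{1/6}/2\big)=\sqrt n+(D+\nu_i/2+o(1))n^{1/6},$$
$$2\sqrt{nT}=2\sqrt n+2Dn^{1/6}-(D^2+o(1))n^{-1/6}.$$
So (B) and (D) give the limiting distribution function $\mathrm{BBP}_{\mathbf b}(\cdot+D^2)$ again.

Take $k=l=1$ and $\nu=\nu'=1$. These Brownian motions are bounded below, so $\langle0,S_n^{\rm Br},0\rangle$ is tight. By (E), $\langle0,S,0\rangle<\infty$.

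For negative drifts, $W^\nu$ and $W^{\nu'}$ tend to $-\infty$. With high probability, uniformly in large $n$, the suprema can therefore be restricted to a compact set. Thus (E) gives $\langle W^\nu,S_n^{\rm Br},W^{\nu'}\rangle\Rightarrow\langle W^\nu,S,W^{\nu'}\rangle$. ∎

The next lemma builds a test function with several sharp peaks from signed mixtures of the $W^\nu$.

**Lemma 7** (after [Vi]). Fix $0<s_1<\dots<s_m$ and $h_1,\dots,h_m\in\mathbb R$. For each large $H$ there are random continuous functions $F,F_1,\dots,F_m$ on $[0,\infty)$ with the following properties.

(i) Each $F_r+H$ has the law of some $W^\nu$ with negative drifts. The law of $F+H$ is $\int\operatorname{Law}(W^\nu)\,\mathsf m(d\nu)$ for a finite signed measure $\mathsf m$ on some $(-\infty,0)^k$.

(ii) $\max_rF_r(s)-s/H\le F(s)\le\max_rF_r(s)$ for all $s$.

(iii) As $H\to\infty$, in probability, $F_r(s_r)\to h_r$, $\sup F_r\to h_r$, and $\sup_{|s-s_r|\ge\delta}F_r(s)\to-\infty$ for each $\delta>0$.

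*Proof.* Put $k_r=\lfloor(H+h_r)^2/(2s_r)\rfloor$ and $\beta_r=\sqrt{2k_r/s_r}$. For large $H$, both are strictly decreasing in $r$. Let $k=k_1$ and $k_{m+1}=0$.

Choose smooth probability densities $\phi_1,\dots,\phi_k$, each supported strictly to the left of the next, such that
$$\operatorname{supp}\phi_i\subset[-\beta_r-1/H,-\beta_r]\qquad\text{when }k-k_r<i\le k-k_{r+1}.$$
Let $\zeta_i$ be independent with densities $\phi_i$. With independent $V_1\ge\dots\ge V_k$ as in (C), define
$$F(s)=s\max_i\{\zeta_i+V_i(1/s)\}-H,\qquad F_r(s)=sV_{k-k_r+1}(1/s)-\beta_rs-H,$$
extended by continuity to $s=0$. Property (ii) follows from the ordering of the $V_i$.

*Proof of (i).* The process $s\mathbf H(1/s)$ is again Hermitian Brownian motion. By (B), $F_r+H$ has the law of $W^\nu$ with $k_r$ drifts equal to $-\beta_r$.

On Gelfand–Tsetlin patterns, consider the compactly supported signed density
$$\psi_k(\lambda^k)=\prod_{i=1}^k\phi_i^{(k-i)}(\lambda_i^k),$$
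where superscripts in parentheses denote derivatives. For each $i<k$, integrate $\lambda_i^k$ over $[\lambda_{i-1}^{k-1},\lambda_i^{k-1}]$, with $\lambda_0^{k-1}=-\infty$. The result is
$$\phi_k(\lambda_k^k)\,\mathbf 1\{\lambda_k^k\ge\lambda_{k-1}^{k-1}\}\prod_{i<k}\Big(\phi_i^{(k-1-i)}(\lambda_i^{k-1})-\phi_i^{(k-1-i)}(\lambda_{i-1}^{k-1})\Big).$$
The factor $i=1$ forces $\lambda_1^{k-1}\in\operatorname{supp}\phi_1$. The subtracted term in the factor $i=2$ then vanishes, which forces $\lambda_2^{k-1}\in\operatorname{supp}\phi_2$, and so on. The indicator is then automatic. So the expression equals $\phi_k(\lambda_k^k)\psi_{k-1}(\lambda^{k-1})$.

By induction, the marginal density of $(\lambda_1^1,\dots,\lambda_k^k)$ is $\prod_i\phi_i$, which is the density of $(\zeta_i)$.

On the other hand, our signed measure is a mixture of uniform patterns with fixed top row $\nu$. The mixing measure is $\mathsf m(d\nu)=\psi_k(\nu)\operatorname{Vol}(\nu)\,d\nu$, where $\operatorname{Vol}(\nu)$ is the volume of the set of such patterns. Apply (C), then time inversion, then (B). This proves (i).

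*Proof of (iii).* Let $W_n$ be the driftless passage value through $n$ lines. In law,
$$F_r(s)=\big(W_{k_r}(s)-\sqrt{8k_rs}\big)-\beta_r(\sqrt s-\sqrt{s_r})^2+h_r+O(1/H),$$
where the last error does not depend on $s$. We have $\beta_r\to\infty$, and the first bracket tends to zero at $s=s_r$ by (D). It therefore suffices to show that
$$\sup_{s\ge0}\frac{W_n(s)-\sqrt{8ns}}{1+s}\to0\quad\text{in probability}.$$
By time inversion we may restrict to $s\le1$. On a grid of mesh $n^{-4}$, (D) gives $W_n(s)\le\sqrt{8ns}+n^{-1/12}$ at all grid points, except with probability $Cn^4e^{-cn^{1/8}}$. Between grid points, $W_n$ increases by at most the sum of the moduli of continuity of the $n$ lines. This sum has mean $O(n^{-1}\sqrt{\log n})$. ∎

**Proposition 8.** For any finitely many real $x_r,h_r$, the process $y\mapsto\max_r\{h_r+S_N(x_r,y)\}$ converges in finite-dimensional distributions to $y\mapsto\max_r\{h_r+S(x_r,y)\}$.

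*Proof.* Fix finitely many real $y_j,g_j$, and put $A(K)=\max_{r,j}\{h_r+K(x_r,y_j)+g_j\}$. It suffices to prove $A(S_N)\Rightarrow A(S)$, since varying the $g_j$ gives the joint distribution functions.

Choose $x_0<\min x_r$ and $y_0>\max y_j$. Take $F,F_r$ from Lemma 7 for the points $s_r=x_r-x_0$ and heights $h_r$. Independently take $G,G_j$ for the points $t_j=y_0-y_j$ and heights $g_j$. For every $K$,
$$F_r(s_r)+K(x_r,y_j)+G_j(t_j)\le\langle F_r,K,G_j\rangle.\tag{14}$$

For $K=S$, both sides tend in probability to $h_r+S(x_r,y_j)+g_j$ as $H\to\infty$. This follows from (iii), the continuity of $S$, and $\langle0,S,0\rangle<\infty$.

For $K=S_N$, both sides converge in law to this same variable as $N\to\infty$ and then $H\to\infty$. For the left side use the one-point limit. For the right side use (i) and Lemma 6. By the sandwich principle, the two sides differ by $o_P(1)$.

By (ii), $\langle F,K,G\rangle$ is at most the largest right side of (14), and at least the largest left side minus $O(1/H)$. Therefore
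$$\langle F,S_N,G\rangle-A(S_N)\to0,\qquad\langle F,S,G\rangle-A(S)\to0\tag{15}$$
in probability, in the same iterated limit.

Now fix $H$ and a bounded continuous $\varphi$. Let $\mathsf m,\mathsf m'$ be the signed measures for $F,G$. By (i),
$$E\varphi(\langle F,S_N,G\rangle)=\iint E\varphi\big(\langle W^\nu,S_N,W^{\nu'}\rangle-2H\big)\,\mathsf m(d\nu)\,\mathsf m'(d\nu').$$
These measures have finite total variation and do not depend on $N$. By Lemma 6 and bounded convergence, the right side tends to $E\varphi(\langle F,S,G\rangle)$. Together with (15), this proves the claim. ∎

## 6. Finite-dimensional convergence to the landscape

Let $\pi_\epsilon(n,\tau)=\big(\tfrac12\alpha\epsilon^2(\tau-\kappa n),\ \gamma^3\epsilon^3n\big)$. Then $\pi_\epsilon[x,t]_\epsilon\to(x,t)$. The next lemma is the slow decorrelation argument of [CFP].

**Lemma 9.** Suppose $\pi_\epsilon\mathbf u_\epsilon\to(x,s)$ and $\pi_\epsilon\mathbf v_\epsilon\to(y,t)$, with $s<t$. Then $\mathcal L_\epsilon(\mathbf u_\epsilon;\mathbf v_\epsilon)\Rightarrow\mathcal L(x,s;y,t)$, and
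$$\mathcal L_\epsilon(\mathbf u_\epsilon;\mathbf v_\epsilon)-\mathcal L_\epsilon(x,s;y,t)\to0\quad\text{in probability}.$$

*Proof.* The first claim is Proposition 5 with $k=0$, $N\sim(t-s)/(\gamma\epsilon)^3$ and $D=(y-x)(t-s)^{-2/3}$.

For the second, put $\mathbf u^-=[x,s-\delta]_\epsilon$ and $\mathbf v^+=[y,t+\delta]_\epsilon$. By (1),
$$\mathcal L_\epsilon(\mathbf u^-;\mathbf u_\epsilon)+\mathcal L_\epsilon(\mathbf u_\epsilon;\mathbf v_\epsilon)+\mathcal L_\epsilon(\mathbf v_\epsilon;\mathbf v^+)\le\mathcal L_\epsilon(\mathbf u^-;\mathbf v^+).$$
Let $\epsilon\to0$ and then $\delta\to0$. By the first claim, the two outer terms on the left vanish, and both sides have the same limit law. The sandwich principle gives $\mathcal L_\epsilon(\mathbf u_\epsilon;\mathbf v_\epsilon)-\mathcal L_\epsilon(\mathbf u^-;\mathbf v^+)\to0$. The same holds for $\mathcal L_\epsilon(x,s;y,t)$. Subtract the two statements. ∎

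**Proposition 10.** On rational arguments, $\mathcal L_\epsilon$ converges to $\mathcal L$ in finite-dimensional distributions.

*Proof.* Each coordinate is tight by Lemma 9. Let $\mathcal M$ be a subsequential limit. It satisfies the triangle inequality (1). Its restrictions to disjoint time intervals are independent, because they come from disjoint sets of rings.

For $f\in{\rm NW}$, rational $s<t$ and rational $y$, define
$$\mathcal K_{s,t}f(y)=\max_x\{f(x)+\mathcal M(x,s;y,t)\}.$$
Let $N=\lfloor(t-s)/(\gamma\epsilon)^3\rfloor$. By translation invariance and Lemma 9, $\mathcal L_\epsilon(\cdot,s;\cdot,t)$ has the same subsequential finite-dimensional limits as
$$(t-s)^{1/3}S_N\big((t-s)^{-2/3}\,\cdot\,,(t-s)^{-2/3}\,\cdot\,\big).$$
Proposition 8 and the scaling invariance of $\mathcal L$ show that $\mathcal K_{s,t}f$ has the law of $\mathfrak h^f(\cdot,t-s)$ on $\mathbb Q$. It therefore extends continuously to $\mathbb R$ with that law. Let $\mathcal K_{s,s}$ be the identity.

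Conditions 1, 2 and 4 of (F) now hold, and condition 3 follows from the triangle inequality. Applying (F) to functions $f$ that are finite at a single point identifies $\mathcal M$ with $\mathcal L$. ∎

## 7. Tightness

Fix $t>0$. Let $\mathbf v(y)$ denote either of the two target curves
$$\mathbf v(y)=[y,t]_\epsilon\qquad\text{or}\qquad\mathbf v(y)=\Big(N,\ \kappa N+\frac{2y}{\alpha\epsilon^2}\Big),\quad N=\Big\lfloor\frac t{(\gamma\epsilon)^3}\Big\rfloor.$$
Put $Q_\epsilon(x,y)=\mathcal L_\epsilon([x,0]_\epsilon;\mathbf v(y))$. Throughout, $y$ ranges over a compact set and $\epsilon$ is small.

For $x\le x'$ and $y\le y'$,
$$Q_\epsilon(x,y')+Q_\epsilon(x',y)\le Q_\epsilon(x,y)+Q_\epsilon(x',y').\tag{16}$$
To see this, let $m\ge m'$ be the two source sites. Write $\mathbf v(y)=(n,\tau)$ and $\mathbf v(y')=(n',\tau')$, so that $n'\le n$ and $\tau'\ge\tau$. If $m>n'$, the left side is $-\infty$. Otherwise, $d((m,0);\mathbf v(y'))-d((m,0);\mathbf v(y))$ counts the departures from $n$ during $(\tau,\tau']$, plus the customers on sites $n'+1,\dots,n$ at time $\tau'$. Both counts can only decrease when the pile is moved back from $m$ to $m'$. This is (16).

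Write $\mu(a)$ for the series $\mu$ with $a$ in place of $\alpha$. The law $\mathsf g_a$ has mean $\mu(a)=-a\frac d{da}\log(a;q)_\infty$ and variance $a\mu'(a)$. Also $\mu'(\alpha)=\kappa$.

Let $\mathfrak h_\epsilon^\nu$ be the stationary solution with $a=\alpha e^{-\epsilon\nu/2}$ and $Y_0(0)=0$. By (A) and Donsker's theorem, both $\mathfrak h^\nu_\epsilon(\cdot,0)$ and $\mathfrak h^\nu_\epsilon(\mathbf v(\cdot))-\mathfrak h^\nu_\epsilon(\mathbf v(0))$ converge to Brownian motion of variance 2 and drift $\nu$. Kolmogorov's inequality on dyadic intervals gives
$$\limsup_{\epsilon\to0}P\big(|\mathfrak h_\epsilon^\nu(x,0)-\nu x|>\lambda+|x|\text{ for some }x\big)\le C/\lambda,\tag{17}$$
with $C$ independent of $\nu$.

**Lemma 11.** For fixed $y$ and $b\ge0$, $\sup_x\{Q_\epsilon(x,y)+b|x|\}$ is tight as $\epsilon\to0$.

*Proof.* The lower bound follows by taking $x=0$. For the upper bound we use an identity of the Rains and Emrah–Janjigian–Seppäläinen type [EJS].

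Let $a=\alpha e^{-\epsilon\nu/2}$ and $a'=ae^{-\epsilon}$. Start with $Y_0(0)=0$ and independent gaps, with law $\mathsf g_a$ on sites $\le0$ and $\mathsf g_{a'}$ on sites $\ge1$. The rescaled initial profile has drift $\nu$ on $x>0$ and drift $\nu+2$ on $x<0$.

Write $\mathbf v(y)=(n,\tau)$. The gaps beyond site $n$ do not affect $Y_n$. The density of the remaining gaps with respect to the stationary law with parameter $a$ is
$$e^{\epsilon Y_n(0)}\big((a';q)_\infty/(a;q)_\infty\big)^n.$$
By Burke's theorem,
$$Ee^{-\epsilon Y_n(\tau)}=\big((a';q)_\infty/(a;q)_\infty\big)^ne^{(a'-a)\tau}.$$
Equivalently,
$$\log Ee^{\mathfrak h_\epsilon(\mathbf v(y))}=\int_{a'}^a\big[n(\mu(r)-\mu(\alpha))-(r-\alpha)\tau\big]\frac{dr}r.$$
The bracket is $(r-\alpha)(\kappa n-\tau)+O(n\epsilon^2)=O(\epsilon^{-1})$, and $\int_{a'}^adr/r=\epsilon$. Hence $\mathfrak h_\epsilon(\mathbf v(y))$ is tight from above.

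By (1), $Q_\epsilon(x,y)\le\mathfrak h_\epsilon(\mathbf v(y))-\mathfrak h_\epsilon(x,0)$ for all $x$. Now use (17), taking $\nu=b+1$ for $x\ge0$ and $\nu=-b-3$ for $x\le0$. ∎

**Lemma 12.** For each $R$, as $\epsilon\to0$ and then $\delta\to0$,
$$\sup\big\{|Q_\epsilon(x,y)-Q_\epsilon(x,y')|:\ |x|,|y|,|y'|\le R,\ |y-y'|\le\delta\big\}\to0\quad\text{in probability}.$$

*Proof.* We compare with stationary solutions, as in [CP]. By (16), for $x\le R$ and $|y|\le R$,
$$Q_\epsilon(x,y)-Q_\epsilon(R+1,y)\le\sup_zQ_\epsilon(z,-R)-Q_\epsilon(R+1,-R)=:Z_\epsilon.$$
The variable $Z_\epsilon$ is tight by Lemmas 9 and 11. By (17), for large $\nu$ the event
$$\sup_{x\le R}\mathfrak h_\epsilon^\nu(x,0)<\mathfrak h_\epsilon^\nu(R+1,0)-Z_\epsilon$$
has asymptotic probability as close to one as we wish. On this event, (6) gives, uniformly for $|y|\le R$,
$$\mathfrak h_\epsilon^\nu(\mathbf v(y))=\sup_{x'>R}\{\mathfrak h_\epsilon^\nu(x',0)+Q_\epsilon(x',y)\}+o_P(1).$$

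Let $|x|\le R$ and $-R\le y\le y'\le R$. Add $\mathfrak h_\epsilon^\nu(x',0)$ to (16) and take the supremum over $x'>R$. We obtain
$$Q_\epsilon(x,y')-Q_\epsilon(x,y)\le\mathfrak h_\epsilon^\nu(\mathbf v(y'))-\mathfrak h_\epsilon^\nu(\mathbf v(y))+o_P(1).$$
The mirror argument, with drift $-\nu$ and $x'<-R$, bounds the same difference from below by the increment of $\mathfrak h_\epsilon^{-\nu}$. Both bounding increment processes have continuous limits. ∎

Regularity in the source variable follows from a symmetry of the colour–position type [BB]. We give a direct proof.

**Lemma 13.** For fixed $\tau$, the array $A(m,n)=d((m,0);(n,\tau))$, $m\le n$, has the same law as the array $A(-n,-m)$.

*Proof.* Restrict to a finite symmetric interval of sites, and set $A(n+1,n)=\infty$. A ring at $n$ acts on the array by the random map
$$R_n:\quad\text{add }\mathbf 1\{U<g_i\}\text{ to }A(i,n)\text{ for all }i\le n,\qquad g_i=A(i,n-1)-A(i,n).$$
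Define also
$$L_m:\quad\text{add }\mathbf 1\{U'<h_j\}\text{ to }A(m,j)\text{ for all }j\ge m,\qquad h_j=A(m+1,j)-A(m,j).$$
Each application uses a fresh mark. The reflection in the lemma conjugates $L_m$ to $R_{-m}$. On the zero array, $L_m0=R_m0$.

We claim that $L_mR_nA$ and $R_nL_mA$ have the same law for every array $A$ reachable from 0 by maps $R$. By the two monotonicity properties in Section 2, such an array has $g_i,h_j\ge0$, with $g_i$ nondecreasing and $h_j$ nonincreasing.

If $m\ge n$, neither map changes the other's thresholds, and the claim is clear. Let $m<n$. Then
$$g_{m+1}-g_m=h_{n-1}-h_n=:e\in[0,\infty].$$
In either order, each map adds the indicators computed from the original array, except for one extra increment of the entry $(m,n)$. This increment is
$$\mathbf 1\{0\le U-g_m<e,\ U'=h_n\}\quad\text{if }R_n\text{ acts first},$$
$$\mathbf 1\{0\le U'-h_n<e,\ U=g_m\}\quad\text{if }L_m\text{ acts first}.$$
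Both vanish outside the event $(U-g_m,U'-h_n)\in[0,e)^2$. On that event, all the original indicators are constant, and the pair $(U-g_m,U'-h_n)$ is exchangeable because the marks are geometric. This proves the claim.

Replace $R_{n_1}0$ by $L_{n_1}0$, commute this map to the outside, and repeat. This gives
$$R_{n_k}\cdots R_{n_1}0\overset d=L_{n_1}\cdots L_{n_k}0.$$
The sequence of ringing sites is i.i.d. uniform with an independent Poisson length. Its law is invariant under reversal and reflection, which proves the lemma. ∎

## 8. Proofs of the main results

**Proof of Theorem 1(a).** By Lemma 12, $\mathcal L_\epsilon(x,0;y,t)$ is asymptotically equicontinuous in $y$, locally uniformly in $x$. Lemma 13 and translation invariance exchange $(x,y)$ with $(-y,-x)$, up to rounding of order $\epsilon^2$. So the same statement holds with the roles of $x$ and $y$ reversed.

By translation invariance, $\mathcal L_\epsilon(\cdot,s;\cdot,t)$ is asymptotically equicontinuous on compact sets for every $s<t$. Together with Proposition 10, this proves (a), jointly for finitely many rational pairs of times.

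Real times follow by approximation. Take rationals $s'\uparrow s$ and $t'\downarrow t$. The sandwich argument of Lemma 9 gives $\mathcal L_\epsilon(x,s';y,t')-\mathcal L_\epsilon(x,s;y,t)\to0$ in probability in the iterated limit, and $\mathcal L$ is continuous. ∎

**Proof of Theorem 1(b).** Take $Q_\epsilon=\mathcal L_\epsilon(\cdot,0;\cdot,t)$ and fix $R$. By (6), uniformly for $|y|\le R$,
$$\mathfrak h_\epsilon(y,t)=\sup_x\{\mathfrak h_\epsilon(x,0)+Q_\epsilon(x,y)\}+o_P(1).\tag{18}$$
By (16), for $\pm x\ge0$ and $|y|\le R$,
$$Q_\epsilon(x,y)\le Q_\epsilon(x,\pm R)+Q_\epsilon(0,y)-Q_\epsilon(0,\pm R).$$
Lemma 11 and part (a) then show that $\sup_{x\in\mathbb R,\,|y|\le R}\{Q_\epsilon(x,y)+b|x|\}$ is tight for every $b$.

The initial profile grows at most linearly. Also, because $f\not\equiv-\infty$, the supremum in (18) is tight from below, uniformly in $|y|\le R$. Hence for large $R'$, with asymptotic probability close to one, that supremum may be restricted to $|x|\le R'$ for all $|y|\le R$.

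Use Skorokhod's theorem to make the convergence in (a) almost sure. For every $y_\epsilon\to y$, admissibility gives
$$\limsup_{\epsilon\to0}\sup_{|x|\le R'}\{\mathfrak h_\epsilon(x,0)+Q_\epsilon(x,y_\epsilon)\}\le\mathfrak h^f(y,t)\le\liminf_{\epsilon\to0}\sup_x\{\mathfrak h_\epsilon(x,0)+Q_\epsilon(x,y_\epsilon)\}.$$
Since $\mathfrak h^f(\cdot,t)$ is continuous, the supremum in (18) converges to it in probability, uniformly on $[-R,R]$. One coupling serves any finite collection of times and initial data, so the convergence is joint. ∎

**Proof of Corollary 2.** (i) With $y=c/(2\gamma^2)$, we have $\xi_N(c)=S_N(0,y)+y^2+O(N^{-1/3})$. Proposition 8 gives the finite-dimensional limits. Lemma 12 for the second target curve gives tightness.

(ii) Here $Y_n(0)=-\mu n+O(1)$, so the data are admissible with $f\equiv0$. They remain so after any shift of labels, together with the corresponding shift of heights. The observed particle may therefore be given label 0. By [MQR], $\mathfrak h^0(y,1)$ has the law of $2^{1/3}\mathcal A_1(2^{-2/3}y)$, with marginal distribution function $F_{\rm GOE}(2^{2/3}r)$. Apply Theorem 1(b) with $\epsilon^{-1}=\gamma(\tau/\kappa)^{1/3}$. ∎
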